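\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{Mthm}{Main Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{eg}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\nvol}{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\title{Bubbling limits of collapsing polarized K\"ahler--Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove the non-collapsing hypothesis from the algebraic theory of K\"ahler--Einstein bubbling at polynomial scales, in every dimension. For an arbitrary algebraic degeneration $X_t$ of polarized Calabi--Yau or canonically polarized manifolds, we prove that all balls of radius $|t|^\alpha$, $\alpha>0$, are uniformly non-collapsed. Along any sequence of fibers, these balls become affinoid domains with klt reduction in a non-archimedean analytification. Each of these domains determines all smaller ones by minimization of the normalized volume, and the bubbling limits are degenerations of the reductions.
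\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a smooth complex algebraic curve with a local parameter $t$ at $0\in S$, and let
\begin{equation}\label{eq:family}
(X,L)\to S\setminus\{0\}
\end{equation}
be a smooth projective polarized family with connected fibers of dimension $n$. Suppose that the relative canonical bundle is either trivial (the \emph{Calabi--Yau case}) or equal to $L$ (the \emph{canonically polarized case}). Each fiber carries a K\"ahler--Einstein metric $g_t$ with K\"ahler form $\omega_t\in2\pi c_1(L_t)$. A \emph{bubbling limit} is a pointed Gromov--Hausdorff limit of $(X_{t_j},r_j^{-2}g_{t_j},p_j)$ with $t_j\to0$ and $r_j\to0$.

When the diameters of the fibers are bounded, the family is called non-collapsing, and there is a general structure theory.

\begin{thm}[Donaldson--Sun \cite{DS2}, Sun \cite{Sun}]
In a non-collapsing family, every bubbling limit is a normal affine variety. For given base points, after passing to a subsequence, there are only finitely many bubbling limits up to scaling.
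\end{thm}

Sun \cite{Sun} and de Borbon--Spotti \cite{dBS} conjectured that these varieties can be computed from the family by algebraic geometry, and Odaka \cite{Od} constructed candidates by weighted blow-ups. For K3 surfaces the answer is as follows.

\begin{thm}[Tazoe \cite{Taz}]
For a non-collapsing family of polarized K3 surfaces, the tree of non-conical bubbling limits at a singular point of the central fiber is computed by the successive leading terms of the localized period map.
\end{thm}

Many degenerations of interest do collapse, for instance large complex structure limits and stable degenerations with a non-klt central fiber. In \cite[Remark 1]{dBS} the bubbling of such families is expected to involve non-archimedean geometry. The first obstacle is that the theory of \cite{DS2}, including its recent extension by Dai--Liu \cite{DL}, starts from a lower volume bound. In the Calabi--Yau case, the sharp diameter estimate of Li--Tosatti \cite{LT} and volume comparison give only $\Vol B(p,r)\ge c\,|\log|t||^{-n}r^{2n}$, which degenerates at every scale. Our first result supplies the missing bound.

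\begin{thm}\label{thm:nc}
For every family \eqref{eq:family} there is $c>0$ such that for all small $t\neq0$, all $p\in X_t$ and all $0<r\le1$,
\begin{equation}\label{eq:nc}
\Vol B(p,r)\ \ge\ c\,\min\Big\{1,\frac{1+|\log r|}{|\log|t||}\Big\}^{n}\,r^{2n}.
\end{equation}
\end{thm}

Thus collapsing can only be seen at scales $|t|^{o(1)}$. The exponent $n$ is optimal (Example \ref{eg:sharp}).

To describe the geometry at the remaining scales we need some notation (see Section \ref{sec:trees}). Fix a sequence $t_j\to0$ and a non-principal ultrafilter, along which all limits are taken. Sequences of complex numbers bounded by a power of $|t_j|$ give a non-archimedean field $\K$ with valuation $v$ and residue field $\kk$. Bounded sequences give a valuation ring $\kk^\circ\subset\kk$ with residue field $\C$. Sequences $p_j\in X_{t_j}$ give the points of $X(\K)$. Put $\varpi=(|t_j|)\in\K$ and, for $\alpha>0$,
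\[
\delta(p,q)=\lim\frac{\log d_{g_{t_j}}(p_j,q_j)}{\log|t_j|},\qquad
D_\alpha(p)=\{q\in X(\K)\mid\delta(p,q)\ge\alpha\}.
\]
The sets $D_\alpha(p)$, ordered by inclusion, form the \emph{metric bubbling trees}. The \emph{exponent} of a bubbling limit is $\lim\log r_j/\log|t_j|$.

\begin{Mthm}
Consider any family \eqref{eq:family}. Let $p\in X(\K)$, $\alpha>0$ and $D=D_\alpha(p)$.
\begin{enumerate}
\item $D$ is an affinoid open subspace of the rigid analytic space $X_\K^{\mathrm{an}}$. Its canonical reduction $Y_\alpha$ is an $n$-dimensional affine klt variety over $\kk$. In the Calabi--Yau case, if $\Omega$ is a holomorphic volume form of unit length, then $\varpi^{-n\alpha}\Omega$ reduces to a trivialization of $K_{Y_\alpha}$.
\item Two points $q,q'\in D$ have the same reduction in $Y_\alpha$ if and only if $\delta(q,q')>\alpha$.
\item Let $y_\alpha\in Y_\alpha$ be the reduction of $p$, and let $w$ be the minimizer of the normalized volume at $y_\alpha$, scaled to have log discrepancy $n$. If $u_1,\dots,u_l$ are functions on $D$ adapted to $w$ (Definition \ref{dfn:adapted}), then for all small $\varepsilon>0$
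\[
D_{\alpha+\varepsilon}(p)=\{q\in D\mid v(u_i(q))\ge\varepsilon\,w(\bar u_i),\ i=1,\dots,l\}.
\]
Consequently the whole tree below $D$ is determined by the affinoid space $D$ alone.
\item Every bubbling limit $Z$ at $p$ of exponent $\alpha$ is a normal affine variety with Euclidean volume growth. It is a degeneration of $Y_\alpha$: there is a flat affine scheme over $\kk^\circ$ with generic fiber $Y_\alpha$ and special fiber $Z$.
\item There is a bubbling limit at $p$ of exponent $\alpha$ which is not a cone at its base point if and only if $\beta\mapsto\nvol(y_\beta\in Y_\beta)$ jumps at $\alpha$. The number of jumps in $[\alpha,\infty)$ is bounded in terms of $\alpha$ and the family. Between consecutive jumps $Y_\beta$ is a fixed K-semistable Fano cone, and after the last jump all bubbling limits are the flat $\C^n$.
\end{enumerate}
\end{Mthm}

Part (3) is a form of the weighted blow-up procedure of \cite{Sun,dBS,Od}. The theorem says that this procedure governs the actual metrics of every degeneration, with no condition on a central fiber or on the base points. It does not say that the initial domain $D$ is independent of the sequence $t_j$, nor which degeneration of $Y_\alpha$ occurs in (4). We return to these points in Section \ref{sec:discussion}.

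Theorem \ref{thm:nc} is proved by counting holomorphic sections with a Gaussian weight. The count is related to the mean value method for harmonic functions \cite{PLi} and to local holomorphic Morse inequalities \cite{Ber}. A bound $C(n)(1+d)^n$ for the dimension of holomorphic functions of growth $d$ under $\mathrm{Ric}\ge0$ was recently proved by Wang \cite{Wang}. Our count keeps track of the volume ratio, and we use it in the opposite direction. The analysis on necks adapts the three circle method of \cite{DS2,Sun}. Ultrafilter fields of this kind have been used for degenerations in complex dynamics by Favre--Gong \cite{FG}.

Section \ref{sec:pre} collects the background, and Section \ref{sec:trees} sets up the trees. Theorem \ref{thm:nc} and the Main Theorem are proved in Section \ref{sec:main}. Section \ref{sec:examples} gives examples and a comparison with the surface case, and Section \ref{sec:discussion} lists open questions. The appendix contains a lemma on deformations of Fano cones.

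\section{Preliminaries}\label{sec:pre}

\subsection{Polynomial estimates}
Replacing $L$ by a power only rescales the metrics. So we assume that $X\subset\mathbb P^N\times(S\setminus\{0\})$, $L=\mathcal O(1)$ and $-g_t\le\mathrm{Ric}(g_t)\le0$. In the canonically polarized case $L_t=K_{X_t}^{a}$ for some $a\ge1$. Write $\Lambda=|\log|t||$.

\begin{lem}\label{lem:poly}
There is $A>0$ such that the following hold for small $t\ne0$.
\begin{enumerate}
\item[(a)] $\omega_t=\omega_\FS+\sqrt{-1}\partial\bar\partial\varphi_t$ with $|\varphi_t|\le A\Lambda$.
\item[(b)] $|t|^A\omega_\FS\le\omega_t\le|t|^{-A}\omega_\FS$.
\item[(c)] For $p\in X_t$, take unitary affine coordinates $(z',z'')\in\C^n\times\C^{N-n}$ centered at $p$ with $T_pX_t=\C^n\times0$. Then $X_t\cap\{|z'|,|z''|<|t|^A\}$ is the graph over $\{|z'|<|t|^A\}$ of a holomorphic map whose derivative has norm at most $1$.
\end{enumerate}
\end{lem}

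\begin{proof}
A semialgebraic function of $t\neq0$ which is locally bounded below by positive constants is bounded below by a power of $|t|$. Applied to the largest radius up to which (c) holds at all points of $X_t$, this gives (c).

Let $\mu_t$ be the volume form defined by an algebraic trivialization of the relative canonical bundle, or by the Fubini--Study metric on $K_{X_t}^a$, according to the case. For the same reason, $\mu_t/\omega_\FS^n$ lies between two powers of $|t|$. In the canonically polarized case $\omega_t^n=e^{\varphi_t/a}\mu_t$, and (a) follows from the maximum principle. In the Calabi--Yau case (a) is \cite[Theorem 1.4]{YLi}. In both cases $\omega_t^n/\omega_\FS^n$ lies between two powers of $|t|$.

The Chern--Lu inequality gives
\[
\Delta_{\omega_t}(\log\tr_{\omega_t}\omega_\FS-C\varphi_t)\ge\tr_{\omega_t}\omega_\FS-C'
\]
with uniform constants. By the maximum principle and (a), $\tr_{\omega_t}\omega_\FS$ is at most a power of $|t|^{-1}$. This is the lower bound in (b). The upper bound then follows from the bound on the volume form.
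\end{proof}

\subsection{Donaldson--Sun theory}\label{sec:DS}
Consider a sequence $(X_{t_j},r_j^{-2}g_{t_j},p_j)$ with $r_j\to0$ whose unit balls at $p_j$ have volume bounded below. Changing $r_j$ by a factor tending to $1$, we may take $b_j=r_j^{-2}$ to be an integer, so the sequence is polarized by $L^{b_j}$. Let $Z$ be a pointed limit. The following facts are proved in \cite[Theorem 1.1, \S\S2.1--2.2]{DS2} under this local volume bound.

\begin{itemize}
\item[(D1)] $Z$ is a connected normal complex space, and the convergence is smooth on its regular locus. Holomorphic functions satisfy uniform interior $C^1$ estimates in terms of their $L^2$ norms, so bounded sequences have holomorphic limits. If $Z$ has Euclidean volume growth, a holomorphic function on $Z$ is, on each ball, a uniform limit of holomorphic functions on the approximating balls.
\item[(D2)] There are $m$ and $c>0$ such that $B(p_j,cr_j)$ is contained in a Stein open subset of $B(p_j,r_j)$, and $L^{mb_j}$ has a holomorphic section on $B(p_j,cr_j)$ whose norm lies between two uniform positive constants.
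\end{itemize}

Apply (D2) to $b_j$ and $b_j+1$, pass to a common $m$ and divide. This gives a section of $L^m$ with the same property. Hence, in both of our cases, a fixed power of the canonical bundle has such a section.

Let $R(Z)$ be the ring of holomorphic functions of polynomial growth, and let $R_{\le d}(Z)$ consist of those of growth order at most $d$. Suppose that the limit is a metric cone $C$ with vertex at the base point.

\begin{itemize}
\item[(D3)] $C$ is a normal affine variety with coordinate ring $R(C)=\bigoplus_{\lambda\ge0}R_\lambda(C)$, graded by the degree of homogeneity. It is a K-semistable Fano cone, and the weights $\lambda$ are algebraic numbers. If $\theta(C)$ is its volume density and $h_C(d)=\dim R_{\le d}(C)$, then
\[
\theta(C)=\lim_{d\to\infty}n!\,h_C(d)/d^n=\nvol(C)/n^n.
\]
\end{itemize}

The affine structure is obtained from (D1) in \cite[\S2.3]{DS2}; see also \cite{LS}. The cone is klt because the limit of the pluricanonical sections above defines a measure of locally finite mass. K-semistability follows from the Ricci-flat cone metric \cite{CS,LX,LWX}, and the algebraicity of the weights follows from volume minimization \cite{DS2}.

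\subsection{Normalized volumes}\label{sec:nvol}
For a klt singularity $y\in Y$ of dimension $n$, $\nvol(y\in Y)$ is the minimum of $A_Y(w)^n\mathrm{vol}(w)$ over valuations $w$ centered at $y$. We use four results.
\begin{itemize}
\item A valuation $w$ with finitely generated $n$-dimensional graded ring is a minimizer if and only if $\Spec\gr_w$ is a K-semistable Fano cone. In that case $w$ has the same log discrepancy and volume as the weight valuation of the cone \cite{LX}.
\item The minimizer is unique up to scaling \cite{XZ1}.
\item $\nvol$ is Zariski lower semicontinuous in $\mathbb Q$-Gorenstein flat families of klt singularities \cite{BL}.
\item In dimension $n$, $\nvol$ takes finitely many values above any positive number \cite{XZ2}.
\end{itemize}

\section{Bubbling trees of polarized degenerations}\label{sec:trees}

\subsection{The asymptotic field}
Fix $t_j\to0$ and a non-principal ultrafilter on $\mathbb N$. Limits in $j$, boundedness and the phrase ``almost all $j$'' refer to this ultrafilter. Let $\mathcal O$ be the ring of sequences $(a_j)$ with $|a_j|\le|t_j|^{-C}$ for some $C$, modulo equality for almost all $j$. It is a valuation ring of the ultrapower of $\C$. Its residue field $\K$ is Robinson's asymptotic field \cite{LR}. This field is algebraically closed and complete for the valuation
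\[
v(a)=\lim\log|a_j|/\log|t_j|.
\]
For $\beta\in\R$ the element $\varpi^\beta=(|t_j|^\beta)$ has valuation $\beta$. Let $\kk$ be the residue field of $(\K,v)$. The bounded sequences map onto a valuation ring $\kk^\circ$ of $\kk$, whose residue map is $(a_j)\mapsto\lim a_j\in\C$.

Evaluation at the points $t_j$ embeds $\C(S)$ in $\mathcal O$. Since $X$ is proper, $X(\mathcal O)$ consists of the sequences $p_j\in X_{t_j}$. Since $X$ is smooth and $\mathcal O$ is henselian, $X(\mathcal O)\to X(\K)$ is onto. By Lemma \ref{lem:poly}(b),(c), two sequences have the same image exactly when $\delta(p,q)=\infty$.

\subsection{Bubbling trees from Gromov--Hausdorff limits}
The triangle inequality shows that $e^{-\delta}$ is an ultrametric on $X(\K)$. Hence two of the sets $D_\alpha(p)$ are nested or disjoint, and $D_\alpha(p)=D_\alpha(q)$ for all $q\in D_\alpha(p)$.

\begin{dfn}
A \emph{scale} is a sequence $r=(r_j)$ of positive numbers whose exponent $\lim\log r_j/\log|t_j|$ lies in $(0,\infty)$. We write $r\ll r'$ if $r_j/r_j'\to0$. Two scales are \emph{equivalent} if neither $r\ll r'$ nor $r'\ll r$. For fixed $p$, put
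\[
Z_r=\lim\,(X_{t_j},r_j^{-2}g_{t_j},p_j).
\]
The scale $r$ is \emph{critical} if $Z_r$ is not a cone with vertex at its base point.
\end{dfn}

The vertex $D_\alpha(p)$ thus groups together the bubbling limits at the scales $|t_j|^{\alpha+o(1)}$.

\subsection{Bubbling trees from affinoid domains}
Let $D=\Sp\cA$ be a reduced affinoid space over $\K$. Its canonical reduction is $Y=\Spec(\cA^\circ/\cA^{\circ\circ})$, where $\cA^\circ$ and $\cA^{\circ\circ}$ consist of the functions of supremum norm $\le1$ and $<1$. The reduction map sends $D$ onto the closed points of $Y$ \cite{BGR}. We write $\bar u$ for the reduction of $u\in\cA^\circ$.

\begin{dfn}\label{dfn:adapted}
Let $w$ be a valuation centered at a closed point $y\in Y$. Functions $u_1,\dots,u_l\in\cA^\circ$ are \emph{adapted to $w$} if the $\bar u_i$ are non-zero, vanish at $y$ and generate $\kk[Y]$, and their initial forms generate $\gr_w\kk[Y]$.
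\end{dfn}

Adapted functions exist whenever $\gr_w\kk[Y]$ is finitely generated. Parts (2) and (3) of the Main Theorem then describe a tree. The branches leaving $D$ are indexed by the closed points of $Y$, and each branch begins with the domains cut out by adapted functions.

\section{Main result}\label{sec:main}

\subsection{Non-collapsing at polynomial scales}

\begin{proof}[Proof of Theorem \ref{thm:nc}]
Fix $t$ and $p$, and write $B_\rho=B(p,\rho)$. By volume comparison we may assume $r=4^{-l}$ for an integer $1\le l\le\Lambda$. Then $r\ge|t|^2$. Sections of $L_t^k$ are measured with the Hermitian metric whose curvature is $k\omega_t$.

\emph{Step 1: many sections with controlled growth.} In the coordinates of Lemma \ref{lem:poly}(c), let $V_k\subset H^0(X_t,L_t^k)$ be the space of polynomials in $z'$ of degree at most $k$. Its dimension is $N_k\ge k^n/n!$. The ball $B_r$ contains the graph over $\{|z'|\le\rho_0\}$, where $\rho_0=|t|^{A+3}$. A polynomial $P$ of degree at most $k$ satisfies Bernstein's inequality
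\[
|P(z')|\le\max\{1,2|z'|/\rho_0\}^k\sup_{|\zeta|\le\rho_0/2}|P(\zeta)|.
\]
Together with the Euclidean mean value inequality and Lemma \ref{lem:poly}(a),(b), this gives
\begin{equation}\label{eq:remez}
\int_{X_t}|s|^2\le e^{C_0k\Lambda}\int_{B_r}|s|^2\qquad(s\in V_k),
\end{equation}
where $C_0\ge1$ depends only on the family.

\emph{Step 2: a good radius.} Let $G(\rho)$ be the Gram determinant of a fixed basis of $V_k$ in $L^2(B_\rho)$. By \eqref{eq:remez}, $G(1)/G(r)\le e^{C_0k\Lambda N_k}$. So some $\rho\in\{r,4r,\dots,1/4\}$ satisfies
\[
G(4\rho)/G(\rho)\le e^{\mu N_k/2},\qquad\mu:=2C_0k\Lambda/l\ \ge2k.
\]
We restrict to an infinite set of $k$ for which $\rho$ is the same. The eigenvalues of the form $\int_{B_{4\rho}}|s|^2$ relative to $\int_{B_\rho}|s|^2$ are at least $1$, so at most half of them exceed $e^\mu$. Hence there is a subspace $V'\subset V_k$ of dimension at least $N_k/2$ on which
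\begin{equation}\label{eq:doubling}
\int_{B_{4\rho}}|s|^2\le e^\mu\int_{B_\rho}|s|^2.
\end{equation}

\emph{Step 3: counting.} Put $\psi=\mu\,d(p,\cdot)^2/(2\rho^2)$. Then $\psi\ge2\mu$ outside $B_{2\rho}$, and $\psi\le\mu/2$ on $B_\rho$. For $s\in V'$, \eqref{eq:doubling} gives
\[
\int_{B_{4\rho}\setminus B_{2\rho}}|s|^2e^{-\psi}\le e^{-\mu/2}\int_{B_\rho}|s|^2e^{-\psi}.
\]
Let $\{s_i\}$ be an orthonormal basis of $V'$ for $\int_{B_{4\rho}}|s|^2e^{-\psi}$, and put $\mathcal B=\sum|s_i|^2e^{-\psi}$. It follows that $\int_{B_{2\rho}}\mathcal B\ge N_k/4$.

By Laplacian comparison, $\Delta\psi\le C(n)\mu\rho^{-2}$ on $B_{4\rho}$ in the sense of distributions. Also $\Delta\log|s|^2\ge-C(n)k$, and $k\le\mu\rho^{-2}$. So $u=|s|^2e^{-\psi}$ satisfies $\Delta u\ge-C(n)\mu\rho^{-2}u$ weakly. The mean value inequality under a lower Ricci bound \cite{PLi}, on balls of radius $\rho/\sqrt\mu$, gives
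\[
u(x)\le\frac{C(n)}{\Vol B(x,\rho/\sqrt\mu)}\int_{B_{4\rho}}u\qquad(x\in B_{2\rho}).
\]
Since $\mathcal B(x)$ is the maximum of $u(x)$ over unit vectors $s\in V'$, we obtain
\[
\frac{k^n}{4\,n!}\le C(n)\int_{B_{2\rho}}\frac{dx}{\Vol B(x,\rho/\sqrt\mu)}.
\]

Now let $k\to\infty$ with $t$ fixed. Since $X_t$ is a fixed compact manifold, the volumes in the denominator are uniformly asymptotic to the Euclidean ones. Dividing by $k^n$ gives
\[
1\le C(n)\Big(\frac{2C_0\Lambda}{l}\Big)^n\frac{\Vol B_{2\rho}}{\rho^{2n}}.
\]
As $r\le2\rho\le1$, volume comparison gives \eqref{eq:nc}.
\end{proof}

\begin{cor}
For all $\alpha,\varepsilon>0$ and all sufficiently small $t$,
\[
\Vol\{x\in X_t\mid|\mathrm{Rm}(g_t)|(x)\ge|t|^{-2\alpha}\}\le|t|^{4\alpha-\varepsilon}.
\]
\end{cor}

\begin{proof}
Let $\rho=|t|^\eta$ with $\eta>0$ small. By Theorem \ref{thm:nc}, $X_t$ is covered by $C_\eta\rho^{-2n}$ uniformly non-collapsed balls of radius $\rho$. By the codimension four estimate of Cheeger--Naber \cite{CN}, the set in question has volume at most $C_\eta\rho^{2n}(|t|^\alpha/\rho)^{4-\eta}$ in each of them.
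\end{proof}

\subsection{Geometry of the bubbling limits}
Fix $p\in X(\K)$. By Theorem \ref{thm:nc}, every $Z_r$ has Euclidean volume growth, and Section \ref{sec:DS} applies to it.

\begin{lem}\label{lem:finite}
The number of inequivalent critical scales of exponent at least $\alpha$ is bounded in terms of $\alpha$ and the family.
\end{lem}

\begin{proof}
If $r$ is critical, the density of $Z_r$ at infinity is strictly smaller than its density at the base point, since volume cones are metric cones \cite{CC}. By volume comparison, the open intervals between these two densities are disjoint for inequivalent scales. Their endpoints are densities of cone limits, and are bounded below by Theorem \ref{thm:nc}. By (D3) and Section \ref{sec:nvol} they lie in a fixed finite set.
\end{proof}

\noindent\textbf{Setting.} Choose a small $\alpha_0>0$ and a large $\alpha_1$, neither of which is the exponent of a critical scale. Put $r^0=\varpi^{\alpha_0}$ and $r^{M+1}=\varpi^{\alpha_1}$, where $r^1\gg\dots\gg r^M$ represent the critical scales in between. The \emph{$a$-th neck} is the set of scales $\rho$ with $r^{a+1}\ll\rho\ll r^a$. Let $\|f\|_\rho^2$ be the average of $|f|^2$ over the ball of radius $\rho$ about the base point, and put
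\[
\nu(f,\rho)=\log_2\big(\|f\|_\rho/\|f\|_{\rho/2}\big).
\]
On a cone, expansion in homogeneous functions shows that $\nu(f,\cdot)$ is strictly increasing unless $f$ is homogeneous, in which case it equals the degree. The letters $d,d',d''$ denote positive \emph{transcendental} numbers. By (D3) they are never weights.

\begin{lem}\label{lem:three}
All cones $Z_\rho$ in the $a$-th neck have the same Hilbert function $h_a$. For each $d$ there is $T=T(d)$ such that, for almost all $j$, the following hold for radii in $[Tr_j^{a+1},r_j^a/T]$.
\begin{enumerate}
\item[(i)] If $f$ is holomorphic on $B(p_j,\rho)$ and $\nu(f,\rho)\le d$, then $\nu(f,\rho')\le d$ for $\rho'\le\rho/2$.
\item[(ii)] The largest dimension of a space of holomorphic functions on $B(p_j,\rho)$ whose non-zero elements satisfy $\nu(f,\rho)\le d$ is $h_a(d)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that a property of radii holds, for each scale of the neck, for almost all $j$. Then it holds on an interval as in the statement. Otherwise we could choose bad radii $\rho_j$ nearly maximizing $\min\{\rho_j/r_j^{a+1},r_j^a/\rho_j\}$, and these would form a scale of the neck. So we fix a scale $\rho$ of the neck and put $C=Z_\rho$.

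For (i) it suffices, by iteration, to treat $\rho'\in[\rho/4,\rho/2]$. Counterexamples with $\|f\|_{\rho/2}=1$ would converge to $F\ne0$ on the unit ball of $C$ with $\nu(F,1)\le d\le\nu(F,s)$ for some $s\le1/2$. Then $F$ would be homogeneous of degree $d$, which is impossible.

Let $n_j(\rho)$ be the dimension in (ii). Approximating $R_{\le d}(C)$ by (D1) gives $n_j(\rho_j)\ge h_C(d)$. A space of larger dimension would converge to a space containing a non-zero $F$ orthogonal to $R_{\le d}(C)$ with $\nu(F,1)\le d$. This is impossible, so $n_j(\rho_j)=h_C(d)$. Equivalent scales give the same cone, so $n_j$ is constant on $[\rho_j/2,\rho_j]$ for almost all $j$. By the first paragraph, $n_j$ is constant on an interval as in the statement. This proves (ii) and the first assertion.
\end{proof}

Parts (ii) and (iii) of the next lemma are proved in \cite[\S3]{DS2} under a diameter bound. We include the argument to show that this bound is not needed.

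\begin{lem}\label{lem:bubble}
Let $Z=Z_{r^a}$ with $1\le a\le M$.
\begin{enumerate}
\item[(i)] $\dim R_{\le d}(Z)=h_{a-1}(d)$.
\item[(ii)] $Z$ is a normal affine variety with coordinate ring $R(Z)$.
\item[(iii)] Every non-zero holomorphic germ $F$ at the base point has $\liminf_{s\to0}\nu(F,s)<\infty$.
\item[(iv)] For each $d$ and all sufficiently small $s$, there is a subspace of $R(Z)$ of dimension $h_a(d)$ on which $\nu(\cdot,s)<d$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take a space as in Lemma \ref{lem:three}(ii) at a scale of the $(a-1)$-st neck. By Lemma \ref{lem:three}(i), bases which are orthonormal at scale $r^a$ converge to $h_{a-1}(d)$ independent elements of $R_{\le d}(Z)$. Their span satisfies $\nu(\cdot,s)\le d$ for $s\ge T(d)$.

Conversely, choose $d<d'<d''$ with $h_{a-1}(d'')=h_{a-1}(d)$, and fix $s_0\ge T(d'),T(d'')$. A non-zero $F\in R_{\le d}(Z)$ has $\nu(F,s)<d'$ for arbitrarily large $s$. By (D1) and Lemma \ref{lem:three}(i), $\nu(F,s_0)\le d'$. Approximating a finite dimensional subspace of $R_{\le d}(Z)$ and applying Lemma \ref{lem:three}(ii) with $d''$, we see that its dimension is at most $h_{a-1}(d)$.

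(ii) Every asymptotic cone $C$ of $Z$ is a cone of the $(a-1)$-st neck, by a diagonal argument. So by (i), $R_{\le d}(Z)$ converges to $R_{\le d}(C)$ under the blow-down. Orthonormalize a basis of $R(Z)$, compatible with the growth filtration, on the balls of radii $|\log|t_j||$. This gives a model of $\gr R(Z)\otimes_\C\kk$ over $\kk^\circ$, free in each degree, with special fiber $R(C)$. By Lemma \ref{lem:alg}(i) in the appendix, $\gr R(Z)$ is a finitely generated normal domain of dimension $n$. Hence so is $R(Z)$.

Consider the map $\Phi:Z\to\Spec R(Z)$. Let $x_i\to\infty$, and blow down by the distance of $x_i$ from the base point. Approximating a function on $C$ which vanishes at the vertex, we find $d$ and $F_i\in R_{\le d}(Z)$ with $F_i(x_i)\to1$ and $F_i\to0$ on bounded sets. Thus $\Phi$ is proper. By (D2), each ball of $Z$ carries a potential for the metric, which is strictly plurisubharmonic by the gradient estimate. So $Z$ contains no compact analytic set of positive dimension, and $\Phi$ is finite.

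Suppose that $x_i$ converges to a regular point of $C$ other than the vertex, and that $\Phi(x_i')=\Phi(x_i)$. The argument for properness shows that $x_i'$ stays bounded in the same blow-down. It has the same limit as $x_i$, because $R(C)$ separates points. Since $R(C)$ gives local coordinates at that point, $\Phi$ is an embedding near $x_i$ and $x_i'=x_i$ for large $i$. Hence $\Phi$ has degree one, and it is an isomorphism by normality.

(iii) Apply Lemma \ref{lem:three} at the outer end of the $a$-th neck and pass to the limit. This gives a space $E_d$ of holomorphic germs on $Z$, of dimension $h_a(d)$, with $\nu(\cdot,s)\le d$ for all small $s$. Suppose that $\nu(F,s)\to\infty$, and put $l=\lceil d\rceil$. All germs in the ideal $(F)+\mathfrak m^l$ are $O(s^l)$ on the ball of radius $s$, so this ideal meets $E_d$ trivially. Its colength is $O(l^{n-1})$, whereas $h_a(d)$ grows like $d^n$. This is a contradiction.

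(iv) Choose $d'<d$ with $h_a(d')=h_a(d)$. By (ii) and Taylor expansion in an affine embedding, $E_{d'}$ can be approximated by subspaces of $R(Z)$, uniformly near the base point.
\end{proof}

Let $H$ be the ring of sequences $f=(f_j)$ such that, for some $c,C>0$, the function $f_j$ is holomorphic on $B(p_j,cr_j^0)$ and bounded by $|t_j|^{-C}$. We call $f$ \emph{negligible} if, at every scale $r$ of exponent greater than $\alpha_0$, $\|f\|_r$ is smaller than every power of $|t_j|$. The quotient $\cH$ of $H$ by the negligible sequences is a $\K$-algebra. In the next lemma, scales have exponents in $(\alpha_0,\alpha_1)$.

\begin{lem}\label{lem:val}
If $f\in H$ is not negligible, then $\nu(f,\cdot)$ is bounded between any two scales, and $f/\|f\|_r$ converges to a non-zero element of $R(Z_r)$. The number
\[
v_\beta(f)=\lim\log\|f\|_r/\log|t_j|
\]
depends only on the exponent $\beta$ of $r$, and is locally Lipschitz in $\beta$. Each $v_\beta$ is a valuation on $\cH$, and $v(f(q))\ge v_\beta(f)$ for $q\in D_\beta(p)$.
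\end{lem}

\begin{proof}
For exponents slightly greater than $\alpha_0$, $\|f\|_r$ lies between two powers of $|t_j|$. The number of dyadic radii between two such exponents is comparable to $|\log|t_j||$. So there are scales, of exponents arbitrarily close to $\alpha_0$, at which $\nu(f,\cdot)$ is bounded.

Lemma \ref{lem:three}(i) carries the bound down the neck, to a fixed multiple of $r^1$. There a normalization of $f$ converges to a non-zero holomorphic function on a ball of $Z_{r^1}$. By the identity theorem and Lemma \ref{lem:bubble}(iii), the bound persists, with a larger $d$, down to a radius $sr^1$ with $s<1/T(d)$. We repeat this for the finitely many necks.

The bound on $\nu$ gives the convergence and the Lipschitz property. Multiplicativity holds because $R(Z_r)$ is a domain. The last inequality is the interior estimate in (D1).
\end{proof}

We say that a sequence $V=(V_j)$ of spaces of functions \emph{converges at scale $\rho$} to a space $E$ if orthonormal bases for $\|\cdot\|_\rho$ converge locally uniformly to a basis of $E$.

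\begin{lem}\label{lem:approx}
\begin{enumerate}
\item[(i)] For each $a$ and $d$ there is $V=V^{(d)}$ which converges to $R_{\le d}(Z_\rho)$ at every scale $\rho$ of the $a$-th neck, and whose unit vectors at these scales belong to $H$.
\item[(ii)] For $r^{M+1}\ll r\ll r^0$, each element of $R(Z_r)$ is the limit at scale $r$ of an element of $H$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:three}(i), a space of dimension $h_a(d)$ with $\nu(\cdot,sr^a)\le d$ for some fixed $s\le1/T(d)$ has the convergence property in (i). For $a=0$ such a space is given by Lemma \ref{lem:three}(ii).

Assume (i) for the $(a-1)$-st neck. By Lemma \ref{lem:bubble}(i), $V^{(d)}$ converges to all of $R_{\le d}(Z_{r^a})$ at scale $r^a$. This proves (ii) for $r^a$. Now lift a basis of the space in Lemma \ref{lem:bubble}(iv) to $H$. The span of the lifts satisfies $\nu(\cdot,sr^a)\le d$, which proves (i) for the $a$-th neck. At each stage the bound on $\nu$ shows that normalizing at a smaller scale costs only a power of $|t_j|$. For scales in a neck, (ii) follows from (i).
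\end{proof}

Put $R_\beta=\{v_\beta\ge0\}/\{v_\beta>0\}$. This is a $\kk$-algebra, and evaluation at $q\in D_\beta(p)$ defines a closed point $\mathrm{red}_\beta(q)$ of $\Spec R_\beta$. We have
\begin{equation}\label{eq:sep}
\mathrm{red}_\beta(q)=\mathrm{red}_\beta(p)\iff\delta(p,q)>\beta.
\end{equation}
The implication $\Leftarrow$ is the gradient estimate. If $\delta(p,q)=\beta$, take $r_j=d(p_j,q_j)$. Since $Z_r$ is affine, Lemma \ref{lem:approx}(ii) gives $f$ with $v_\beta(f)=0$ and $\lim(f_j(q_j)-f_j(p_j))\neq0$. This proves $\Rightarrow$.

\subsection{Expansions along a neck}
Fix scales $r'\gg r''$ in the same neck, with exponents $\alpha_0<\beta'<\beta''<\alpha_1$. Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the weights of the cones in this neck, repeated with multiplicity.

\begin{prop}\label{prop:exp}
There are $e_i\in\cH$ such that each $f\in\cH$ has a unique expansion $f=\sum c_ie_i$ with $c_i\in\K$, convergent for $v_\beta$ when $\beta\in(\beta',\beta'']$. Moreover
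\begin{equation}\label{eq:gauss}
v_\beta(f)=\min_i\,(v(c_i)+\lambda_i\beta)\qquad(\beta'\le\beta\le\beta'').
\end{equation}
\end{prop}

\begin{proof}
We define spaces $E_\lambda$ by induction on the weight. Choose $d$ between $\lambda$ and the next weight. Let $E_\lambda$ consist of the elements of $V^{(d)}$ orthogonal at scale $r''$ to all $E_{\lambda'}$ with $\lambda'<\lambda$. Then $E_\lambda$ converges to $R_\lambda(Z_{r''})$ at scale $r''$.

At a scale $\rho$ between $r''$ and $r'$, unit vectors $e\in E_\lambda$ converge to elements of $R_{\le\lambda}(Z_\rho)$. If such a limit had a component of lower degree, then $\nu(e,4\rho)\le d'$ for some $d'<\lambda$. Lemma \ref{lem:three}(i) would give $\nu(e,r'')\le d'$, which is false. So $E_\lambda$ converges to $R_\lambda(Z_\rho)$ at every such scale. In particular $\nu(e,\rho)\to\lambda$ uniformly in $e\in E_\lambda$ and $\rho$, and different $E_\lambda$ are asymptotically orthogonal at each scale.

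Choose bases $e_i$ of the spaces $E_\lambda$ which are orthogonal at scale $r''$, with $\|e_i\|_{r''}=(r'')^{\lambda_i}$. Then \eqref{eq:gauss} holds for finite sums.

For $f\in H$, let $c_i$ be its Fourier coefficients at scale $r''$, and put $P=\sum_{\lambda_i<d}c_ie_i$ and $g=f-P$. If $g\ne0$, then $\nu(g,r'')>d$. Otherwise a normalization of $g$ would converge to a non-zero function orthogonal to $R_{\le d}(Z_{r''})$ with $\nu(\cdot,1)\le d$. By Lemma \ref{lem:three}(i), $\nu(g,\rho)>d$ for $2r''\le\rho\le r'$. On the other hand $\lim\nu(P,\rho)<d$ if $P\neq0$. Hence $\|P+g\|_\rho/\|P\|_\rho$ cannot tend to zero, and
\[
v_\beta(f)=\min\{v_\beta(P),v_\beta(g)\},\qquad v_\beta(g)\ge v_{\beta'}(f)+d(\beta-\beta').
\]
Letting $d\to\infty$ proves the convergence and \eqref{eq:gauss} for $\beta>\beta'$. Uniqueness follows from \eqref{eq:gauss} for finite sums. The slopes of $\beta\mapsto v_\beta(f)$ are bounded by Lemma \ref{lem:val}, so only finitely many indices attain the minimum on $(\beta',\beta'')$. By continuity, \eqref{eq:gauss} also holds at $\beta'$.
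\end{proof}

\begin{prop}\label{prop:red}
There is a K-semistable Fano cone $\Spec W$ over $\kk$, with weights $\lambda_i$ and with weight valuation of log discrepancy $n$, such that the following hold.
\begin{enumerate}
\item[(i)] For $\beta'<\beta<\beta''$, $R_\beta=W$, and $\mathrm{red}_\beta(p)$ is the vertex.
\item[(ii)] $R_{\beta''}$ has an increasing filtration with graded ring $W$, and $\Spec R_{\beta''}$ is a klt variety. In the Calabi--Yau case, $\varpi^{-n\beta''}\Omega$ reduces to a trivialization of its canonical sheaf.
\item[(iii)] The right derivative of $v_\beta$ at $\beta'$ induces a valuation $w$ on $R_{\beta'}$, centered at $\mathrm{red}_{\beta'}(p)$, with $\gr_wR_{\beta'}=W$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\beta>\beta'$, the classes $\bar e_i$ of $\varpi^{-\lambda_i\beta}e_i$ form a $\kk$-basis of $R_\beta$. Write $e_ae_b=\sum c_{ab}^ie_i$. By \eqref{eq:gauss}, the affine function
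\[
\beta\mapsto v(c_{ab}^i)+(\lambda_i-\lambda_a-\lambda_b)\beta
\]
is non-negative on $[\beta',\beta'']$, and $\bar e_i$ occurs in $\bar e_a\bar e_b$ exactly where it vanishes. At an interior point this forces $\lambda_i=\lambda_a+\lambda_b$. At $\beta''$ it forces $\lambda_i\le\lambda_a+\lambda_b$. So the residues of the $c_{ab}^i$ with $\lambda_i=\lambda_a+\lambda_b$ define a graded algebra $W$, which equals $R_\beta$ in (i) and $\gr R_{\beta''}$ in (ii). Since $v(e_i(p))\ge\lambda_i\beta''$, the point $p$ reduces to the vertex in (i).

If $v_{\beta'}(f)=0$, the right derivative of $v_\beta(f)$ is
\[
w(\bar f)=\min\{\lambda_i\mid v(c_i)+\lambda_i\beta'=0\}.
\]
It depends only on $\bar f$, and it is a valuation because each $v_\beta$ is. The formula shows that the initial forms of the $\bar e_i$ are a basis of $\gr_w$, with the multiplication of $W$. If $w(\bar f)>0$, then $v(f(p))\ge v_\beta(f)>0$ for $\beta$ slightly greater than $\beta'$. This proves (iii).

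It remains to study the singularities. When $\lambda_i=\lambda_a+\lambda_b$, the Fourier coefficient $c_{ab}^i$ is a bounded sequence converging to the corresponding structure constant of $R(C)$, where $C=Z_{r''}$. So $\bigoplus\kk^\circ\bar e_i$ is a model of $W$ with special fiber $R(C)$.

By Section \ref{sec:DS} there is a section $\sigma$ of a power $K_{X_{t_j}}^m$ on $B(p_j,cr_j^0)$ whose norm lies between two positive constants. In the Calabi--Yau case take $m=1$ and $\sigma=\Omega$. For $mn$ elements $f_{ab}\in\cH$ put
\[
\tau(f)=\sigma^{-1}\bigotimes_{a=1}^m(df_{a1}\wedge\dots\wedge df_{an})\in\cH.
\]
The gradient estimate gives $v_\beta(\tau(f))\ge\sum v_\beta(f_{ab})-mn\beta$. Thus $\varpi^{mn\beta}\tau$ induces an $m$-bracket on $R_\beta$, in the sense of the appendix. We argue with the coefficients of $\tau$ as we did with the $c_{ab}^i$. The bracket on $W$ is homogeneous of degree $-mn$, and it is the leading part of the bracket on $R_{\beta''}$. Its coefficients lie in $\kk^\circ$. It specializes to the inverse of $\lim(r'')^{-mn}\sigma$, which has no zero or pole on the regular locus of $C$. Lemma \ref{lem:alg} now gives the remaining assertions.
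\end{proof}

\subsection{Proof of the main theorem}
Fix $\alpha$, and choose $\alpha_0<\alpha<\alpha_1$ as in the Setting. By Lemma \ref{lem:finite}, all scales of exponent slightly less than $\alpha$ lie in one neck, the \emph{outer neck}. It also contains a scale of exponent $\alpha$. Indeed, we may take $|\log|t_j||$ times the largest critical scale of exponent $\alpha$, or $\varpi^\alpha$ if there is none. In the same way, the \emph{inner neck} contains all scales of exponent slightly greater than $\alpha$, and a scale of exponent $\alpha$.

\medskip\noindent\emph{Step 1: the affinoid algebra.}
Apply Propositions \ref{prop:exp} and \ref{prop:red} to the outer neck with $\beta''=\alpha$, and let $\cA$ be the completion of $\cH$ for $v_\alpha$. Among the functions $\varpi^{-\lambda_i\alpha}e_i$ with $i>0$, choose $z_1,\dots,z_l$ whose classes generate $W$. Then choose monomials $M_i$ in these functions, of weight $\lambda_i$, whose classes form a basis of $W$. Their reductions are a basis of $R_\alpha$, so they are orthonormal for $v_\alpha$.

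Fix $\beta\in(\beta',\alpha)$. Normalize the $M_i$ and $e_i$ for $v_\beta$, and consider the square matrix of coefficients of the $M_i$ with respect to the $e_i$, in weights less than $d$. Its entries have non-negative valuation, and its reduction is invertible because $R_\beta=W$. Hence for $f\in\cH$ there is a combination $P_d$ of these monomials which has the same coefficients as $f$ in weights less than $d$, and satisfies $v_\beta(P_d)\ge v_\beta(f)$. By \eqref{eq:gauss},
\[
v_\alpha(f-P_d)\ge v_\beta(f)+d(\alpha-\beta)\longrightarrow\infty.
\]
So the $M_i$ are an orthonormal basis of $\cA$, and $\K\langle z_1,\dots,z_l\rangle\to\cA$ is onto. Thus $\cA$ is affinoid. Its norm is multiplicative, hence equal to the supremum norm. So $\cA$ is a domain whose canonical reduction is $R_\alpha$, and it has dimension $n$.

\medskip\noindent\emph{Step 2: its points.}
We use the following division property.
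\begin{itemize}
\item[($*$)] If $f_1,\dots,f_s\in H$ satisfy $\sum|f_i|\ge|t_j|^C$ on $B(p_j,cr_j^0)$, then they generate the unit ideal of $\cH$.
\end{itemize}
To see this, take a Stein neighborhood from (D2) inside this ball, and give $K_{X_{t_j}}^{-1}$ the flat metric defined by $\sigma$. Skoda's division theorem \cite{Sk} gives holomorphic $h_i$ on this neighborhood with $\sum f_ih_i=1$ and
\[
\int|h|^2|f|^{-2(n+1)}\le C\int|f|^{-2(n+2)}.
\]
By the interior estimate, $h_i\in H$.

We may also apply ($*$) with $\alpha_0$ replaced by $\beta$. This does not change $\cA$, because the proof of Proposition \ref{prop:exp} applies with the same $e_i$ on a shorter interval ending at $\alpha$.

Each $q\in D$ defines a point of $\Sp\cA$ by evaluation, by Lemma \ref{lem:val}. By the gradient estimate this point depends only on the class of $q$ in $X(\K)$. Conversely, let $\chi:\cA\to\K$ be a point, and put $a_i=\chi(z_i)$, so that $v(a_i)\ge0$. The functions $z_i-a_i$ do not generate the unit ideal. By ($*$) there is $q$ with $\delta(p,q)\ge\beta$ and $z_i(q)=a_i$ in $\K$ for all $i$.

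Suppose that $\gamma=\delta(p,q)<\alpha$. By \eqref{eq:sep} and Proposition \ref{prop:red}(i), $\mathrm{red}_\gamma(q)$ is not the vertex of $\Spec W$. So some $z_i$, of weight $\lambda>0$, has $v(z_i(q))=\lambda(\gamma-\alpha)<0$. This contradicts $v(a_i)\ge0$. Hence $q\in D$, and $\chi$ is evaluation at $q$.

\medskip\noindent\emph{Step 3: proof of (1) and (2).}
By Section \ref{sec:DS}, a power $L^m$ has a section $e$ on $B(p_j,cr_j^0)$ whose norm lies between two positive constants. Divide the monomials of degree $m$ in the homogeneous coordinates of $\mathbb P^N$ by $e$. By Lemma \ref{lem:poly}(a), the quotients belong to $H$ and satisfy the hypothesis of ($*$). They therefore define a morphism
\[
\iota:\Sp\cA\to X_\K^{\mathrm{an}},
\]
which sends evaluation at $q$ to $q$. By Step 2, $\iota$ is injective with image $D$.

Near each point, $\iota$ restricts to a finite morphism between affinoid neighborhoods \cite[\S3.1]{Berk}. The source is reduced of pure dimension $n$, and the target is smooth of dimension $n$. The degree is one, since $\iota$ is injective and the characteristic is zero. So this finite morphism is an isomorphism. By the Gerritzen--Grauert theorem \cite[\S7.3.5]{BGR}, $\iota$ identifies $\Sp\cA$ with an affinoid open subspace.

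In particular, $\cA$ and $Y_\alpha=\Spec R_\alpha$ depend only on the set $D$. Part (1) now follows from Proposition \ref{prop:red}(ii). Part (2) follows from \eqref{eq:sep}, since any point of $D$ can serve as the center.

\medskip\noindent\emph{Step 4: proof of (3).}
Apply the two propositions to the inner neck with $\beta'=\alpha$, and call the resulting graded algebra $W_+$. By Proposition \ref{prop:red}(iii) and Section \ref{sec:nvol}, the right derivative $w$ of $v_\beta$ at $\alpha$ is the minimizer of the normalized volume at $y_\alpha$, with log discrepancy $n$. Its graded ring $W_+$ is finitely generated.

Let $u_i$ be adapted to $w$, and put $w_i=w(\bar u_i)>0$. Changing $u_i$ by an element with $v_\alpha\ge1$ does not affect the assertion for small $\varepsilon$, so we may assume $u_i\in\cH$. Choose $\varepsilon$ so small that
\[
v_\gamma(u_i)=w_i(\gamma-\alpha)\qquad(\alpha\le\gamma\le\alpha+\varepsilon).
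\]
Then $v(u_i(q))\ge\varepsilon w_i$ on $D_{\alpha+\varepsilon}(p)$.

Conversely, let $q\in D$ with $\gamma=\delta(p,q)<\alpha+\varepsilon$. The reductions of the functions $\varpi^{-w_i(\gamma-\alpha)}u_i$ generate $R_\gamma$ and vanish at $\mathrm{red}_\gamma(p)$. For $\gamma=\alpha$ this is part of Definition \ref{dfn:adapted}. For $\gamma>\alpha$, \eqref{eq:gauss} identifies these reductions with the initial forms of the $\bar u_i$ in $W_+=R_\gamma$. By \eqref{eq:sep}, one of them is non-zero at $\mathrm{red}_\gamma(q)$. For this index, $v(u_i(q))=w_i(\gamma-\alpha)<\varepsilon w_i$. This proves the formula.

The formula continues the family $D_\beta(p)$ beyond any given exponent, and $D_\beta(p)=\bigcap_{\gamma<\beta}D_\gamma(p)$. Hence $D$ and $p$ determine $D_{\alpha+\varepsilon}(p)$ for all $\varepsilon>0$.

\medskip\noindent\emph{Step 5: proof of (4).}
Let $r$ be a scale of exponent $\alpha$. Then $Z_r$ has Euclidean volume growth by Theorem \ref{thm:nc}, and it is a normal affine variety by (D3) or Lemma \ref{lem:bubble}. Let $R^\circ\subset R_\alpha$ be the image of the sequences $f\in H$ for which $\|f\|_r$ is bounded. It is a torsion-free, hence flat, $\kk^\circ$-algebra. Normalizing by $\|f\|_r$ shows that $R^\circ\otimes_{\kk^\circ}\kk=R_\alpha$.

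Taking limits at scale $r$ gives a homomorphism $R^\circ\to R(Z_r)$, which is onto by Lemma \ref{lem:approx}(ii). By Lemma \ref{lem:val}, its kernel consists of the classes with $\|f\|_r\to0$. These form the ideal generated by the maximal ideal of $\kk^\circ$. So $\Spec R^\circ$ is the required degeneration.

\medskip\noindent\emph{Step 6: proof of (5).}
By Step 4 and (D3), $\nvol(y_\alpha\in Y_\alpha)/n^n$ is the density of the cones in the inner neck. Its left limit at $\alpha$ is therefore the density of the cones in the outer neck. By the proof of Lemma \ref{lem:finite}, these differ exactly when there is a critical scale of exponent $\alpha$. Lemma \ref{lem:finite} bounds the number of jumps, and Proposition \ref{prop:red}(i) describes $Y_\beta$ between them.

Finally, take $\alpha_0$ beyond the last jump, and so large that the coordinates $z'$ of Lemma \ref{lem:poly}(c) belong to $H$ and are bounded by $1$. Let $h$ be the Hilbert function of the remaining neck. Let $l$ be a positive integer and $l<d<l+1$, and suppose that $h(d)<\binom{n+l}{n}$. For any $\beta''$, there is then a non-zero polynomial $P\in\K[z']$ of degree at most $l$ whose coefficients $c_i$ vanish for $\lambda_i<d$. Normalize $P$ to have Gauss norm $1$. By \eqref{eq:gauss} and Lemma \ref{lem:poly},
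\[
d(\beta''-\beta')\le v_{\beta''}(P)\le l(\beta''+A).
\]
This is false for large $\beta''$. So $h(d)\ge\binom{n+l}{n}$, the density of the cones is $1$, and they are flat. \qed

\section{Examples}\label{sec:examples}

\subsection{Optimality of the volume estimate}
\begin{eg}\label{eg:sharp}
Let $\Sigma_t$ be a family of curves of genus at least two which acquires a node. The shortest closed geodesic has length comparable to $\Lambda^{-1}$, and so is the area of a unit ball centered on it. Hence $X_t=\Sigma_t^n$ has unit balls of volume comparable to $\Lambda^{-n}$. So the exponent $n$ in \eqref{eq:nc} cannot be lowered.
\end{eg}

\subsection{Comparison with the surface case}
\begin{eg}
Let $n=2$, and suppose that a vertex $D=D_\alpha(p)$ is the affinoid space
\[
\Big\{xy=\prod_{i=0}^k(z-a_i),\quad v(x),v(y),v(z)\ge0\Big\},\qquad v(a_i)>0,\quad\sum a_i=0,
\]
with $p=(0,0,a_0)$. Its reduction is the $A_k$ singularity. The minimizer gives $x,y,z$ the weights $k+1,k+1,2$. Put $b=\min v(a_i)$. Applying part (3) of the Main Theorem at each exponent gives
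\[
D_{\alpha+\varepsilon}(p)=\{v(x),v(y)\ge(k+1)\varepsilon,\ v(z)\ge2\varepsilon\}\qquad(0\le\varepsilon\le b/2).
\]
The next jump is at $\alpha+b/2$, where the reduction is $xy=\prod(z-\overline{\varpi^{-b}a_i})$. Its singular points correspond to the clusters of those $a_i$ which have the same leading term. This is the rule found in \cite{dBS} for Gibbons--Hawking metrics and in \cite{Taz} for non-collapsing K3 surfaces. Here it holds below any such vertex, also in a collapsing family of K3 surfaces or of canonically polarized surfaces.
\end{eg}

\section{Discussion}\label{sec:discussion}

The Main Theorem determines the tree below each of its vertices. What remains of the collapsing problem is the limit $\alpha\to0$, where the lower bound $c\alpha^n$ for the density degenerates.

\medskip\noindent\textbf{Question 1.} Is the density bounded below independently of $\alpha$? By Lemma \ref{lem:finite}, this would exclude an accumulation of jumps at $0$.

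\medskip\noindent\textbf{Question 2.} If $p$ comes from a section of the family, is the open domain $\bigcup_{\alpha>0}D_\alpha(p)$ independent of the sequence $t_j$, after extension to a common field? Can it be read off from the non-archimedean Calabi--Yau metric?

\medskip
The field $\K$ does not distinguish between $|t|^\alpha$ and $|t|^\alpha|\log|t||$. For this reason, part (4) does not single out the degeneration of $Y_\alpha$ which occurs at a given scale, and we do not prove that bubbling limits are independent of subsequences.

\appendix
\section{Notes on deformations of Fano cones}

An \emph{$m$-bracket} on an algebra $R$ of relative dimension $n$ is a homomorphism $\tau:(\Lambda^n\Omega^1_R)^{\otimes m}\to R$. Equivalently, it is a function of $m$ groups of $n$ variables which is a derivation in each variable and alternating in each group. On a normal variety it is a section of $-mK$. We call it \emph{non-degenerate} if it has no zero on the regular locus.

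\begin{lem}\label{lem:alg}
Let $W^\circ$ be an $\R_{\ge0}$-graded $\kk^\circ$-algebra whose graded pieces are free of finite rank. Suppose that its special fiber is the ring of a K-semistable Fano cone $C$ of dimension $n$, graded by the Reeb field. Put $W=W^\circ\otimes\kk$.
\begin{enumerate}
\item[(i)] $W$ is a finitely generated normal domain of dimension $n$.
\item[(ii)] Suppose that $W^\circ$ has a homogeneous $m$-bracket $\tau$ of degree $-mn$ which is non-degenerate on $C$. Then $\tau$ is non-degenerate on $\Spec W$, and $\Spec W$ is a K-semistable Fano cone whose weight valuation has log discrepancy $n$.
\item[(iii)] In the situation of (ii), let $R$ be a $\kk$-algebra with an exhaustive increasing filtration such that $\gr R=W$. Suppose that $R$ has an $m$-bracket with leading part $\tau$. Then $\Spec R$ is a klt variety, and this bracket is non-degenerate.
\end{enumerate}
\end{lem}

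\begin{proof}
We first note an openness property. Let $\mathcal Y\to B$ be a flat family of finite type over a smooth variety, with a relative $m$-bracket. Suppose that near a point $y$ the fiber through $y$ is klt and the bracket is non-degenerate on it. Then the same holds for all fibers near $y$. Indeed, normality is open. The zero locus of the bracket on the relative smooth locus is a divisor. If its closure contained $y$, it would meet the fiber through $y$ in dimension at least $n-1$, and hence would meet the regular locus of that fiber. So $mK_{\mathcal Y/B}$ is trivial near $y$, and the klt property is open by inversion of adjunction \cite{KM}.

(i) By Nakayama's lemma in each degree, lifts of homogeneous generators of $R(C)$ generate $W^\circ$. So $W^\circ$ is a $\kk^\circ$-point of a multigraded Hilbert scheme, which is of finite type \cite{HS}. Hence $W^\circ$, and $\tau$ if it is given, are defined over a finitely generated $\C$-subalgebra of $\kk^\circ$. Resolve the spectrum of this subalgebra. We obtain a flat family of cones over a smooth irreducible variety $B$, with one closed fiber equal to $C$ and with $\Spec W$ as a geometric generic fiber. The torus action contracts each fiber to its vertex, so it suffices to check open invariant conditions at the vertices. Thus the fibers near $C$ are normal and connected, which proves (i).

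(ii) In the same way, the fibers near $C$ are klt, with non-degenerate bracket. On each of them the weight valuation has log discrepancy $n$, because $\tau^{-1}$ has weight $mn$. Its volume is fixed by the Hilbert function. So its normalized volume is $\nvol(C)$. By lower semicontinuity it is a minimizer on all closed fibers over a Zariski neighborhood, and these fibers are K-semistable.

The family and this neighborhood are defined over a countable algebraically closed field $F\subset\C$. The algebraically closed fields $\kk$ and $\C$ have the same cardinality, so they are isomorphic over $F$. Such an isomorphism identifies $\Spec W$ with one of these closed fibers.

(iii) Lift homogeneous generators of $W$ to write $R=\kk[z]/I$. The ideal $I_W$ of $W$ is generated by the leading forms of finitely many elements of $I$. Perturb the Reeb field to a nearby rational vector of its torus. For a small perturbation these leading forms are unchanged, and so are the leading parts of the values of the bracket on the generators. The new initial ideal of $I$ contains the prime ideal $I_W$ and has the same dimension, so it equals $I_W$.

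The Rees construction now gives a $\mathbb G_m$-equivariant flat family over $\mathbb A^1$ with a relative bracket. Its central fiber is $\Spec W$, and its other fibers are $\Spec R$. Every orbit has the vertex of the central fiber in its closure. The openness property completes the proof.
\end{proof}

\end{document}
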